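\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\allowdisplaybreaks[4]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The scalar-plus-compact property can be inherited by all subspaces of the domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an infinite-dimensional separable reflexive Banach space $X$, over either scalar field, such that every bounded linear operator from a closed subspace of $X$ into $X$ is a scalar multiple of the inclusion plus a compact operator. In particular, all closed subspaces of $X$ have the scalar-plus-compact property. This answers negatively the question, studied by Gowers and by Schlumprecht, of whether every infinite-dimensional Banach space has a subspace carrying an operator of some other form. As an application, every infinite-dimensional subspace of $X$ gives rise to a pair whose weak maximizing property is lost on a subspace of the domain.
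\end{abstract}

\section{Introduction}

Let $E$ and $F$ be Banach spaces. Following Aron, Garc\'ia, Pellegrino and Teixeira \cite{aron}, we say that $(E,F)$ has the {\it weak maximizing property} (WMP) when an operator $T:E\to F$ must attain its norm as soon as $\|Tx_k\|\to\|T\|$ for some sequence $(x_k)\subset S_E$ that is not weakly null. Dantas, Jung and Mart\'inez-Cervantes \cite{djm} asked whether this property survives when $E$ is replaced by a closed subspace, and Costa, Miranda and Ribeiro \cite{cmr} have recently shown that it does not. Their example rests on an isomorphic phenomenon: they produce a reflexive space that contains $\ell_2$, although all operators from it into $\ell_2$ are compact. Thus a space may have few operators while its subspaces have many.

How severe a shortage of operators can be shared by all subspaces of the domain? For two different spaces the answer is classical: by the proof of Pitt's theorem, all operators from subspaces of $\ell_p$ into $\ell_q$ are compact when $1\le q<p<\infty$. When the range is the space itself, the inclusion and the compact operators are always present, and the problem is whether anything else has to be.

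\medskip

\noindent{\bf Question 1.} Is there an infinite-dimensional Banach space $E$ such that every operator from a closed subspace of $E$ into $E$ is a scalar multiple of the inclusion plus a compact operator?

\medskip

Gowers and Maurey \cite{gm} built a space with this property for strictly singular operators in place of compact ones; see also \cite{ferenczi}. Gowers \cite{gowersremark} showed that their space does not answer Question 1, and Androulakis and Schlumprecht \cite{as} later found a strictly singular non-compact operator defined on the whole of it.

A space has the {\it scalar-plus-compact property} if every operator on it is a compact perturbation of a multiple of the identity. The existence of such an infinite-dimensional space, a problem of Lindenstrauss \cite{lindenstrauss}, was established by Argyros and Haydon \cite{ah}. This property, too, can be lost on subspaces.

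\begin{example}\label{example} \rm
Suppose that $E$ contains a normalized unconditional basic sequence $(u_k)$, with closed span $Y$. Then $Tu_k=(-1)^ku_k$ defines a bounded operator on $Y$. Both of its eigenspaces are infinite-dimensional, so $T-cI$ is not compact for any scalar $c$. By \cite{afh}, there is a space with the scalar-plus-compact property that contains $\ell_2$, and so has such a subspace $Y$.
\end{example}

This leads to a formally weaker version of Question 1. It is the subject of Schlumprecht's paper \cite{schlumprecht}, which asks whether every infinite-dimensional space has a subspace failing the property.

\medskip

\noindent{\bf Question 2.} Is there an infinite-dimensional Banach space all of whose closed subspaces have the scalar-plus-compact property?

\medskip

Conditions on spreading models that rule this out are given in \cite{aost,schlumprecht}. The closest positive result known to us is due to Argyros and Motakis \cite{am}: there is a reflexive space on each of whose subspaces every operator is scalar plus strictly singular, and every product of three strictly singular operators is compact. As far as we know, both questions have remained open. We answer them affirmatively.

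\medskip

\noindent{\bf Main Theorem.} {\it Let $\K=\mathbb R$ or $\mathbb C$. There is an infinite-dimensional separable reflexive Banach space $X$ over $\K$ with the following property. For every closed subspace $Y\subseteq X$ and every bounded linear operator $T:Y\to X$, there is $c\in\K$ such that $T-c\iota_Y$ is compact, where $\iota_Y:Y\to X$ is the inclusion.}

\medskip

The conclusion passes to infinite-dimensional closed subspaces of $X$, so there is also an example with a Schauder basis. Returning to the WMP, the theorem shows that inside $X$ the phenomenon discovered in \cite{cmr} occurs everywhere.

\begin{corollary}\label{corwmp}
Let $Y$ and $Z$ be infinite-dimensional closed subspaces of $X$ such that the quotient map $X\to X/Z$ is not compact on $Y$; for instance, let $Z$ be a subspace of $Y$ of infinite codimension. Then $(Y\oplus_\infty\K,Z)$ has the {\rm WMP}, but $Y$ has a closed subspace $E$ for which $(E\oplus_\infty\K,Z)$ does not.
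\end{corollary}

The one deep result used in the proof of the Main Theorem is the solution of the distortion problem by Odell and Schlumprecht \cite{os}. The coding of functionals comes from Maurey and Rosenthal \cite{mr}, and its use to restrict operators comes from \cite{gm}. Implicitly defined norms involving $\ell_2$-sums appear in \cite{gowerstree,oskrivine}, and Lemma \ref{delta} is in the spirit of the work of Amemiya and Ito \cite{ai} on the James tree space.

All operators are bounded and linear, and $B_E$ and $S_E$ are the closed unit ball and the unit sphere of $E$. The letter $X$ always stands for the space constructed below.

\section{The space and the proofs}

We first describe the plan. The norm of $X$ is the $\ell_2$-sum of seminorms $q_n$, so each $x\in X$ has a {\it profile} $\Lambda x=(q_n(x))_n\in\ell_2$. We apply the almost orthogonal sets of Odell and Schlumprecht to profiles, and this divides functionals into types. The seminorms $q_n$ are in turn defined by coded sums of functionals of different types.

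In the usual constructions, vectors of a prescribed type are found only after passing to special blocks of a given sequence. An operator may be small on these blocks, and so one obtains only strict singularity. Here, Proposition \ref{key} shows that profiles along a suitable subsequence of {\it any} weakly null sequence can be bounded as if the space were $\ell_2$, provided that signs are chosen well. We can then reach every type while keeping a non-compact operator large.

In this section $\ell_2$ is the real sequence space, with inner product $\langle\cdot,\cdot\rangle$, unit vectors $e_n$ and the coordinatewise order. A {\it block sequence} is a sequence of finitely supported vectors with successive supports. Multiplication by $\one_{>R}$ or $\one_{\le R}$ keeps the indicated coordinates.

\subsection{The construction of the space $X$}

We use the theorem of Odell and Schlumprecht in the following form; see \cite[Section 3]{os} and also \cite[Chapter 13]{bl}.

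\begin{theorem}[Odell--Schlumprecht]\label{OS}
There are sets $C_j\subset S_{\ell_2}$ and positive numbers $\gamma_j\downarrow0$ such that each $C_j$ is at distance zero from the linear span of every normalized block sequence, and
$$\langle |u|,|w|\rangle\le\gamma_{\min(i,j)}\qquad\text{whenever } u\in C_i,\ w\in C_j,\ i\ne j.$$
\end{theorem}

\begin{lemma}\label{sets}
There are sets $A_1,A_2,\ldots$ of finitely supported nonnegative vectors in $B_{\ell_2}$ with the following properties.

\noindent{\rm (A1)} Every $\lambda\in A_j$ is supported in $[j,\infty)$, and $0\le\beta\le\lambda$ implies $\beta\in A_j$.

\noindent{\rm (A2)} If $\lambda\in A_i$, $\mu\in A_j$ and $i\ne j$, then $\langle\lambda,\mu\rangle\le4^{-\min(i,j)}$.

\noindent{\rm (A3)} For every $j$ and every block sequence $(\xi_k)$ of nonzero nonnegative vectors, $A_j$ contains a unit vector $\sum_ka_k\xi_k$ with all $a_k\ge0$.
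\end{lemma}

\begin{proof}
Keeping only a subsequence of the sets $C_j$, we may assume that $3\gamma_j\le4^{-j}$. Let $A_j$ consist of the finitely supported $\lambda\ge0$ that are supported in $[j,\infty)$ and satisfy $\lambda\le\lambda'$ for some $\lambda'\in B_{\ell_2}$ at distance at most $\gamma_j$ from a vector $|u|$, $u\in C_j$. Then (A1) is clear, and the inner product in (A2) is at most $\gamma_{\min(i,j)}+\gamma_i+\gamma_j$. For (A3), take a unit vector $\sum_{k\ge j}b_k\xi_k$, with finitely many terms, within $\gamma_j$ of $C_j$, and put $a_k=|b_k|$.
\end{proof}

By Kahane's inequality \cite[11.1]{djt}, there is an absolute constant $C_0\ge1$ such that
\begin{equation}\label{kahane}
\bigl(\E\,p(z)^{16}\bigr)^{1/16}\le C_0\,\E\,p(z)
\end{equation}
whenever $p$ is a seminorm on a vector space and $z=\sum_k\eps_kz_k$ is a finite sum with independent uniform signs. Fix $n_0\in\N$ with $2^{n_0}\ge6C_0$, and set
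$$N_n=2^{12(n+n_0)},\qquad \theta_n=2^{-4(n+n_0)}.$$
We shall need the relations
\begin{equation}\label{param}
\sum_n n\theta_n\le\frac12,\qquad 3C_0\theta_nN_n^{1/4}\le2^{-n-1},\qquad \theta_nN_n^{1/2}\longrightarrow\infty.
\end{equation}
In particular, $\theta=(\theta_n)$ satisfies $\|\theta\|_2\le1/2$.

A scalar is {\it rational} if its real and imaginary parts are rational. Let $\Q$ be the countable set of finitely supported sequences of rational scalars. We regard $f\in\Q$ as the functional $f(x)=\sum_nf(n)x(n)$ on $\K^\N$, and write $e_n^*$ for the coordinate functionals. The {\it rational hull} of a subset of $\Q$ consists of the finite sums $\sum_ic_ig_i$ of its elements $g_i$, with $c_i$ rational and $\sum_i|c_i|\le1$.

A {\it tuple} of {\it order} $n\in\N$ and {\it label} $m\in\N$ is an expression
$$s=(n,m,f_1,\ldots,f_d),\qquad 0\le d\le N_n,\quad f_i\in\Q.$$
Its initial segments are $s|_i=(n,m,f_1,\ldots,f_i)$ for $0\le i\le d$, and we put $\phi_s=f_1+\cdots+f_d$. Fix an injection $\sigma$ from the countable set of tuples into $\N$. We call $\sigma(s)$ the {\it code} of $s$, and $\sigma(s|_{i-1})$ the {\it type} of its $i$th entry. The entries of a tuple have distinct types, and the type of an entry determines everything that precedes it.

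We now define sets $W_n^r,V_j^r\subset\Q$ by induction on $r$. Let $W_n^0$ be the rational hull of $\{e_n^*\}$. Given the sets $W_n^r$ for all $n$, put
$$V_j^r=\Bigl\{\sum_n\beta(n)g_n:\ \beta\in A_j\text{ has rational coordinates},\ g_n\in W_n^r\Bigr\}.$$
Let $W_n^{r+1}$ be the rational hull of $W_n^r$ together with all functionals $\theta_n\phi_s$, where $s=(n,m,f_1,\ldots,f_d)$ and $f_i\in V^r_{\sigma(s|_{i-1})}$ for every $i$. Finally, set
$$W_n=\bigcup_rW_n^r,\qquad V_j=\bigcup_rV_j^r.$$
Thus $V_j$ consists of the sums $\sum_n\beta(n)g_n$ with $\beta\in A_j$ rational and $g_n\in W_n$. A tuple $s$ is {\it special} if $f_i\in V_{\sigma(s|_{i-1})}$ for every $i$. Initial segments of special tuples are special.

For $x\in\K^\N$, define $q_n(x)=\sup_{g\in W_n}|g(x)|$. By construction,
\begin{equation}\label{qn}
q_n(x)=\max\Bigl\{|x(n)|,\ \theta_n\sup\bigl\{|\phi_s(x)|:s\text{ special of order }n\bigr\}\Bigr\}.
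\end{equation}
Our space is
$$X=\Bigl\{x\in\K^\N:\ \|x\|:=\Bigl(\sum_nq_n(x)^2\Bigr)^{1/2}<\infty\Bigr\}.$$
For $x\in X$, write
$$\Lambda x=(q_n(x))_n,\qquad \tau_R(x)=\|\one_{>R}\Lambda x\|_2,\qquad p_j(x)=\sup_{f\in V_j}|f(x)|.$$
Both $\tau_R$ and $p_j$ are seminorms, $\tau_R(x)\to0$ as $R\to\infty$, and (A1) gives
\begin{equation}\label{pj}
p_j(x)\le\sup_{\lambda\in A_j}\langle\lambda,\Lambda x\rangle\le\tau_{j-1}(x)\le\|x\|.
\end{equation}

\begin{lemma}\label{banach}
The space $X$ is an infinite-dimensional Banach space, and $B_X$ is compact for coordinatewise convergence.
\end{lemma}

\begin{proof}
The elements of $\Q$ are continuous for the product topology of $\K^\N$, so $\|\cdot\|$ is lower semicontinuous. Since also $|x(n)|\le\|x\|$, the ball $B_X$ is compact in that topology and $X$ is complete.

It remains to show that each unit vector $e_t$ belongs to $X$. We prove by induction on $r$ that
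$$|g(e_t)|\le\delta_{nt}+2t\theta_n\qquad(n\in\N,\ g\in W_n^r).$$
This is clear for $r=0$. If it holds for $r$ and $f\in V_j^r$, then by (A1)
$$|f(e_t)|\le\chi_j+2t\sum_{n\ge j}\theta_n,$$
where $\chi_j=1$ for $j\le t$ and $\chi_j=0$ otherwise. The entries of a tuple have distinct types. Hence every $s$ used in the definition of $W_n^{r+1}$ satisfies
$$|\phi_s(e_t)|\le t+2t\sum_kk\theta_k\le2t.$$
The bound passes to rational hulls, which completes the induction. Thus $\|e_t\|\le1+t$.
\end{proof}

The next lemma contains the two basic estimates. The first says that a vector is large for only a few types. The second is the way in which the coding is used.

\begin{lemma}\label{basic}
Let $J\subset\N$ be finite.

\noindent{\rm (1)} For every $x\in X$, we have $\sum_{j\in J}p_j(x)\le\sqrt{2|J|}\,\|x\|$.

\noindent{\rm (2)} Every special tuple $s$ of order $n$ has an initial segment $s'$, with $\sigma(s')\in J$ or $\phi_{s'}=0$, such that
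$$|\phi_s(x)|\le|\phi_{s'}(x)|+\|x\|+N_n\sup_{j\notin J}p_j(x)\qquad(x\in X).$$
\end{lemma}

\begin{proof}
(1) If $\lambda_j\in A_j$ for $j\in J$, then (A2) gives
$$\Bigl\|\sum_{j\in J}\lambda_j\Bigr\|_2^2\le|J|+2|J|\sum_j4^{-j}\le2|J|.$$
Now apply \eqref{pj} and the Cauchy--Schwarz inequality.

(2) If no entry of $s$ has its type in $J$, take $s'=s|_0$. Otherwise, let $f_i$ be the last entry with type in $J$ and take $s'=s|_{i-1}$. Then $|f_i(x)|\le\|x\|$, and the at most $N_n$ later entries have types outside $J$.
\end{proof}

\begin{proposition}\label{reflexive}
The space $X$ is separable and reflexive.
\end{proposition}

\begin{proof}
We first show that a coordinatewise null sequence $(x_k)\subset B_X$ is weakly null. Put
$$\kappa=\sup_{x^*\in B_{X^*}}\limsup_k|x^*(x_k)|.$$
Let $H_n\subset B_{X^*}$ be the weak$^*$ closure of the set formed by $e_n^*$ and the functionals $\theta_n\phi_s$, with $s$ special of order $n$. We claim that
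\begin{equation}\label{cluster}
\limsup_k|g(x_k)|\le\theta_n\kappa\qquad(g\in H_n).
\end{equation}
This is clear for $g=e_n^*$. Otherwise, $g$ is the limit of a net $\theta_n\phi_{s_\alpha}$. Passing to a subnet, assume that the tuples have the same length, that their $i$th entries converge weak$^*$ to some $f_i\in B_{X^*}$, and that the type of the $i$th entry either is constant or tends to infinity. In the latter case $f_i=0$, by \eqref{pj}. If no type is constant, then $g=0$. If $i$ is the last position with constant type, then $s_\alpha|_{i-1}$ does not depend on $\alpha$, so $g=\theta_n(\psi+f_i)$ with $\psi\in\Q$. Since $\psi(x_k)\to0$, we obtain \eqref{cluster}.

By \eqref{qn}, $X$ embeds isometrically in the $\ell_2$-sum of the spaces $C(H_n)$. Hence each $x^*\in B_{X^*}$ has a representation
$$x^*(x)=\sum_n\int_{H_n}g(x)\,d\mu_n(g),\qquad\sum_n\|\mu_n\|^2\le1.$$
Fatou's lemma and \eqref{cluster} give, for every $R$,
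$$\limsup_k|x^*(x_k)|\le\kappa\sum_{n\le R}\theta_n\|\mu_n\|+\Bigl(\sum_{n>R}\|\mu_n\|^2\Bigr)^{1/2}.$$
Letting $R\to\infty$, we get $\kappa\le\kappa/2$, and so $\kappa=0$.

By Lemma \ref{banach}, every bounded sequence has a subsequence converging coordinatewise to an element of $X$. We have just seen that this convergence is weak, so $X$ is reflexive. The functionals $e_n^*$ separate points and therefore span a dense subspace of $X^*$. Thus $X^*$ and $X$ are separable.
\end{proof}

\subsection{Weakly null sequences in $X$}

We begin by showing that, along a weakly null sequence that is not norm null, part of the profile escapes to infinity.

\begin{lemma}\label{escape}
If $(y_k)$ is weakly null and $\lim_{R\to\infty}\limsup_k\tau_R(y_k)=0$, then $\|y_k\|\to0$.
\end{lemma}

\begin{proof}
Let $\kappa=\limsup_k\|y_k\|$. Apply Lemma \ref{basic}(2) with $J=\{1,\ldots,R\}$. Only finitely many tuples $s'$ have their code in $J$, and $\phi_{s'}(y_k)\to0$ for each of them. By \eqref{qn} and \eqref{pj},
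$$\limsup_kq_n(y_k)\le\theta_n\Bigl(\kappa+N_n\limsup_k\tau_R(y_k)\Bigr).$$
Letting $R\to\infty$ gives $\limsup_kq_n(y_k)\le\theta_n\kappa$ for every $n$. Consequently, $\kappa\le\|\theta\|_2\,\kappa+\limsup_k\tau_R(y_k)$ for every $R$, and so $\kappa=0$.
\end{proof}

It follows that two asymptotically independent sequences can be separated using only distant seminorms.

\begin{lemma}\label{separate}
Let $(x_k)\subset S_X$ and $(y_k)\subset X$ be weakly null, with $\inf_k\dist(y_k,\K x_k)>0$. After passing to a subsequence, there are $\delta>0$, a block sequence $(\beta_k)$ of nonnegative rational vectors in $B_{\ell_2}$, and functionals
$$h_k=\sum_n\beta_k(n)g_{k,n},\qquad g_{k,n}\in W_n,$$
such that $h_k(x_k)\to0$ and $h_k(y_k)\to\delta$.
\end{lemma}

\begin{proof}
Give $\K^2$ the maximum norm. The seminorms $(b,c)\mapsto\tau_R(by_k+cx_k)$ are uniformly Lipschitz. Passing to a subsequence, we may assume that for each $R$ they converge, uniformly on the unit sphere, to a seminorm $\pi_R$. The $\pi_R$ decrease to a seminorm $\pi$. If $\pi(b,c)=0$, then $\|by_k+cx_k\|\to0$ by Lemma \ref{escape}, and our assumptions force $b=c=0$. So there is $\delta>0$ with $\pi\ge3\delta\|\cdot\|_\infty$.

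Fix $R$. For every sufficiently large $k$, we have $\tau_R(by_k+cx_k)\ge2\delta\|(b,c)\|_\infty$ for all $(b,c)$. Given such a $k$, choose $R'>R$ with $\tau_{R'}(x_k)+\tau_{R'}(y_k)\le\delta$. Then
\begin{equation}\label{window}
\Bigl(\sum_{R<n\le R'}q_n(by_k+cx_k)^2\Bigr)^{1/2}\ge\delta|b|\qquad(b,c\in\K).
\end{equation}
Consider the pairs $(h(y_k),h(x_k))$, where $h=\sum_{R<n\le R'}\beta(n)g_n$, the vector $\beta\in B_{\ell_2}$ is nonnegative and rational, and $g_n\in W_n$. They form a bounded set that is stable under rational convex combinations and under multiplication by rational scalars of modulus at most one. Its closure $D$ is therefore compact and absolutely convex. Moreover, $\max_{(u,w)\in D}|bu+cw|$ is the left side of \eqref{window}. By the separation theorem, $(\delta,0)\in D$.

We can thus find $h$ with $(h(y_k),h(x_k))$ as close to $(\delta,0)$ as we wish. Repeating the argument on successive intervals $(R,R']$ proves the lemma.
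\end{proof}

We now turn to upper estimates.

\begin{lemma}\label{delta}
Let $n\in\N$. Every weakly null sequence in $B_X$ has a subsequence $(x_l)$ such that, for every special tuple $s$ of order $n$, the inequality $|\phi_s(x_l)|\le3$ fails for at most one $l$.
\end{lemma}

\begin{proof}
Put $J_l=\{j:p_j(x_l)>1/N_n\}$. By Lemma \ref{basic}(1), $|J_l|\le2N_n^2$. Let $\Sigma_l$ be the set of all initial segments of tuples of order $n$ whose code lies in $J_l$. Then $|\Sigma_l|\le2N_n^2(N_n+1)$. A sequence of finite sets of bounded size has a subsequence with constant pairwise intersection, by the $\Delta$-system lemma. So we may assume that $\Sigma_l\cap\Sigma_{l'}=\Sigma$ for all $l\ne l'$. As $\Sigma$ is finite, we may also assume that $|\phi_{s'}(x_l)|\le1$ for all $s'\in\Sigma$ and all $l$.

Let $s$ be special of order $n$. Lemma \ref{basic}(2), applied to $J_l$, gives an initial segment $s_l$ of $s$ with
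$$|\phi_s(x_l)|\le|\phi_{s_l}(x_l)|+2.$$
If $|\phi_s(x_l)|>3$, it follows that $s_l\in\Sigma_l\setminus\Sigma$. Suppose this happens for two different indices $l$ and $l'$. One of the two tuples, say $s_l$, is an initial segment of the other. Then $s_l\in\Sigma_l\cap\Sigma_{l'}=\Sigma$, a contradiction.
\end{proof}

The following proposition is the main step. It is essential that the error $v$ does not depend on the coefficients.

\begin{proposition}\label{key}
Every weakly null sequence in $B_X$ has a subsequence $(x_k)$ for which there are a block sequence $(\eta_k)$ of nonnegative vectors in $B_{\ell_2}$ and a nonnegative $v\in\ell_2$ with the following property. For every finitely supported $a\ge0$ with $\|a\|_2\le1$, there are signs $\eps_k=\pm1$ such that
$$\Lambda\Bigl(\sum_k\eps_ka_kx_k\Bigr)\le\sum_ka_k\eta_k+v.$$
\end{proposition}

\begin{proof}
{\it The subsequence.} We may assume that the profiles converge coordinatewise to some $w\in B_{\ell_2}$. We select the terms $x_k$ and integers $0=r_0<r_1<\cdots$ inductively, writing $I_k=(r_{k-1},r_k]\cap\N$. At step $k$, we first choose $x_k$ among the terms still available so that
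$$\bigl\|\one_{\le r_{k-1}}\bigl(|\Lambda x_k-w|+|x_k|\bigr)\bigr\|_2\le2^{-k}.$$
Next we choose $r_k>r_{k-1}$ with $\tau_{r_k}(x_k)\le2^{-k}$. Finally, we thin out the later terms by applying Lemma \ref{delta} for each $n\in I_k$. This ensures that:
\begin{itemize}
\item[$(*)$] if $n\in I_k$ and $s$ is special of order $n$, then $|\phi_s(x_l)|\le3$ for all $l>k$, with at most one exception.
\end{itemize}
Define
$$\eta_k=\one_{I_k}\Lambda x_k,\qquad d_k=\one_{\le r_{k-1}}\bigl(|\Lambda x_k-w|+|x_k|\bigr)+\one_{>r_k}\Lambda x_k,\qquad u=w+\sum_kd_k.$$
Then $\|u\|_2\le3$. For $n\in I_k$, we have
\begin{equation}\label{off}
\begin{aligned}
&q_n(x_l)=d_l(n)&&(l<k),\\
&q_n(x_l)\le w(n)+d_l(n)\quad\text{and}\quad|x_l(n)|\le d_l(n)&&(l>k).
\end{aligned}
\end{equation}

{\it A fixed coordinate.} Fix $a$, let $z=\sum_l\eps_la_lx_l$ with independent uniform signs, and put $\nu=(\E\|z\|^2)^{1/2}<\infty$. Fix $k$ and $n\in I_k$, and write $N=N_n$.

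Let $t_j=\E\,p_j(z)$. By Lemma \ref{basic}(1), $\sum_{j\in J}t_j\le\sqrt{2|J|}\,\nu$ for every finite $J$. So the $r$th largest of the numbers $t_j$ is at most $\nu\sqrt{2/r}$. Let $J$ be a set of $N^4$ indices carrying the largest values; it does not depend on the signs. By \eqref{kahane},
\begin{equation}\label{smalltypes}
\E\sup_{j\notin J}p_j(z)^4\le C_0^4\sum_{j\notin J}t_j^4\le C_0^4\sum_{r>N^4}\frac{4\nu^4}{r^2}\le\frac{4C_0^4\nu^4}{N^4}.
\end{equation}

Let $\mathcal S$ be the set of special tuples of order $n$ whose code lies in $J$, so that $|\mathcal S|\le N^4$. For $s\in\mathcal S$, put
$$G_s=\sum_{\substack{l>k\\|\phi_s(x_l)|\le3}}\eps_la_l\phi_s(x_l).$$
Since $\E|G_s|^2\le9$, inequality \eqref{kahane} gives
\begin{equation}\label{gs}
\Bigl(\E\max_{s\in\mathcal S}|G_s|^{16}\Bigr)^{1/16}\le3C_0|\mathcal S|^{1/16}\le3C_0N^{1/4}.
\end{equation}
The terms of $\phi_s(z)$ that are missing from $G_s$ are those with $l\le k$ and, by $(*)$, at most one with $l>k$. Since $\theta_n|\phi_s|\le q_n$ and $a_l\le1$, it follows from \eqref{off} that
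$$\theta_n|\phi_s(z)|\le a_k\eta_k(n)+u(n)+\theta_n|G_s|\qquad(s\in\mathcal S).$$
Also $|z(n)|\le a_k\eta_k(n)+u(n)$, again by \eqref{off}. Combining these bounds with Lemma \ref{basic}(2) and \eqref{qn}, we obtain
\begin{equation}\label{pointwise}
q_n(z)\le a_k\eta_k(n)+u(n)+\omega(n),
\end{equation}
where
$$\omega(n)=\theta_n\Bigl(\max_{s\in\mathcal S}|G_s|+\|z\|+N\sup_{j\notin J}p_j(z)\Bigr),$$
an empty maximum being zero. By \eqref{smalltypes}, \eqref{gs} and \eqref{param},
\begin{equation}\label{omega}
\bigl(\E\,\omega(n)^2\bigr)^{1/2}\le\theta_n\bigl(3C_0N^{1/4}+\nu+\sqrt2\,C_0\nu\bigr)\le2^{-n-1}(1+\nu).
\end{equation}

{\it The choice of signs.} Inequality \eqref{pointwise} says that $\Lambda z\le\sum_ka_k\eta_k+u+\omega$. Taking norms and using \eqref{omega}, we get
$$\nu\le1+3+\frac{1+\nu}{2},$$
that is, $\nu\le9$. Hence $\E\sum_n2^n\omega(n)^2\le25$. For some choice of signs, we therefore have $\omega(n)\le5\cdot2^{-n/2}$ for all $n$ simultaneously. The vector $v(n)=u(n)+5\cdot2^{-n/2}$ has the required property.
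\end{proof}

Note that the conclusions of Lemma \ref{separate} and Proposition \ref{key} persist on passing to further subsequences.

\subsection{The proof of the Main Theorem}

\begin{proposition}\label{line}
Let $Y$ be a closed subspace of $X$ and let $T:Y\to X$ be an operator. Then $\dist(Tx_k,\K x_k)\to0$ for every weakly null sequence $(x_k)\subset S_Y$.
\end{proposition}

\begin{proof}
Suppose not, and put $y_k=Tx_k$. After passing to a subsequence, Lemma \ref{separate} provides $\delta$, $(\beta_k)$ and $(h_k)$, and Proposition \ref{key} provides $(\eta_k)$ and $v$. Set
$$\xi_k=\eta_k+\beta_k+e_k\in\ell_2,\qquad\text{so that}\quad1\le\|\xi_k\|_2\le3.$$
The supports of the $\xi_k$ are finite and move to infinity. The sequences $(x_k)$ and $(y_k)$ are weakly null, and $(h_k)$ is weak$^*$ null because $|h_k|\le\tau_R$ when $\beta_k$ vanishes on $[1,R]$. Passing to a further subsequence, we may thus assume that $(\xi_k)$ is a block sequence, that $\sum_k|x_k(t)|<\infty$ for every $t$, and that
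\begin{equation}\label{biorth}
\sum_{k,l}|h_k(x_l)|\le1,\qquad\sum_{k,l}|h_k(y_l)-\delta\,\delta_{kl}|\le1.
\end{equation}

{\it The parameters.} Fix $\bar n\in\N$ and write $N=N_{\bar n}$. Choose $R$, and then $R'$, so that
\begin{equation}\label{RR}
N\|\one_{>R}v\|_2\le1,\qquad N\bigl(4^{-R'}+\|\one_{>R'}v\|_2\bigr)\le\frac1{N_R}.
\end{equation}
Let $\mathcal F$ be the finite set of tuples with code at most $R'$, and choose $m\in\N$ that is not the label of any of them. Choose $k_0$ such that
\begin{equation}\label{far}
\sum_{k>k_0}|\phi_s(x_k)|\le1\quad(s\in\mathcal F),\qquad\sum_{k>k_0}|x_k(n)|\le\theta_n\quad(n\le R).
\end{equation}

{\it The test vector.} We construct a special tuple $\bar s=(\bar n,m,f_1,\ldots,f_N)$, successive finite sets $E_1,\ldots,E_N\subset(k_0,\infty)$ and vectors $z_1,\ldots,z_N\in Y$. Suppose that the first $i-1$ steps have been carried out, and let
$$j_i=\sigma(\bar n,m,f_1,\ldots,f_{i-1}).$$
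Then $j_i>R'$ by the choice of $m$. By (A3), there are a finite set $E_i$, lying after $k_0$ and after the previous sets, and numbers $a_k>0$ such that
$$\zeta_i=\sum_{k\in E_i}a_k\xi_k\in A_{j_i},\qquad\|\zeta_i\|_2=1.$$
In particular, $1/9\le\sum_{k\in E_i}a_k^2\le1$. Proposition \ref{key} gives signs $\eps_k$, $k\in E_i$, for which
$$z_i=\sum_{k\in E_i}\eps_ka_kx_k\qquad\text{satisfies}\qquad\Lambda z_i\le\zeta_i+v.$$
Choose rational numbers $a_k'\in[a_k/2,a_k]$ and put $f_i=\sum_{k\in E_i}\eps_ka_k'h_k$. The vectors $\beta_k$ are disjointly supported, $\sum_{k\in E_i}a_k'\beta_k\le\zeta_i$, and the sets $W_n$ are symmetric. Hence $f_i\in V_{j_i}$, which completes the step.

Let $z=z_1+\cdots+z_N$. Since $\bar s$ is special, \eqref{qn} and \eqref{biorth} give
\begin{equation}\label{lower}
\|Tz\|\ge\theta_{\bar n}|\phi_{\bar s}(Tz)|\ge\theta_{\bar n}\Bigl(\delta\sum_{i=1}^N\sum_{k\in E_i}a_k'a_k-1\Bigr)\ge\theta_{\bar n}\Bigl(\frac{\delta N}{18}-1\Bigr).
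\end{equation}

{\it The norm of the test vector.} We have
\begin{equation}\label{profilez}
\Lambda z\le\zeta_1+\cdots+\zeta_N+Nv,
\end{equation}
and the $\zeta_i$ are disjointly supported unit vectors. By \eqref{RR},
\begin{equation}\label{tailz}
\tau_R(z)\le\sqrt N+1.
\end{equation}
To estimate the first $R$ seminorms, put $J=\{1,\ldots,R'\}\cup\{j_1,\ldots,j_N\}$. If $j\notin J$, then \eqref{pj}, \eqref{profilez}, (A1), (A2) and \eqref{RR} yield
$$p_j(z)\le N4^{-R'}+N\|\one_{>R'}v\|_2\le\frac1{N_R}.$$
Now let $s'$ be a tuple with $\sigma(s')\in J$. Since $\sigma$ is injective, $s'$ either belongs to $\mathcal F$ or is an initial segment of $\bar s$. We have $|\phi_{s'}(z)|\le1$ in both cases, by \eqref{far} in the first and by \eqref{biorth} in the second. Lemma \ref{basic}(2) therefore shows that
$$|\phi_s(z)|\le\|z\|+2$$
for every special tuple $s$ of order $n\le R$. Moreover, $|z(n)|\le\theta_n$ for $n\le R$ by \eqref{far}. Thus $q_n(z)\le\theta_n(\|z\|+2)$ for these $n$. Together with \eqref{tailz}, this gives
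$$\|z\|\le\tfrac12\bigl(\|z\|+2\bigr)+\sqrt N+1,$$
and hence $\|z\|\le6\sqrt N$.

Comparing with \eqref{lower}, we conclude that
$$\|T\|\ge\frac{\theta_{\bar n}}{6\sqrt{N_{\bar n}}}\Bigl(\frac{\delta N_{\bar n}}{18}-1\Bigr).$$
The number $\delta$ does not depend on $\bar n$, so by \eqref{param} the right side tends to infinity with $\bar n$. This contradicts the boundedness of $T$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Lemma \ref{banach} and Proposition \ref{reflexive}, $X$ is infinite-dimensional, separable and reflexive. Let $T:Y\to X$ be an operator; we may assume that $Y$ is infinite-dimensional. Proposition \ref{line} has the following consequence: for every operator $S:Y\to X$, every weakly null sequence in $Y$ that is bounded away from zero has a subsequence $(w_k)$ with $Sw_k-bw_k\to0$ for some scalar $b$.

Choose a weakly null sequence $(x_k)\subset S_Y$ and $c\in\K$ with $Tx_k-cx_k\to0$. Put $S=T-c\iota_Y$, so that $Sx_k\to0$, and suppose that $S$ is not compact. By reflexivity, there is a weakly null sequence $(x_k')\subset S_Y$ with $\inf_k\|Sx_k'\|>0$. Passing to a subsequence, we have $Sx_k'-bx_k'\to0$ for some $b\ne0$.

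Let $w_k=x_k+x_k'$. Then $Sw_k-bx_k'\to0$, so $\|w_k\|$ is eventually bounded away from zero. Along a further subsequence, $Sw_k-b'w_k\to0$ for some $b'$. Therefore
$$(b-b')x_k'-b'x_k\longrightarrow0.$$
Applying $S$ gives $(b-b')b=0$, so $b'=b$. But then $bx_k\to0$, which is impossible. Hence $T-c\iota_Y$ is compact.
\end{proof}

\begin{remark} \rm
The word ``compact'' in the Main Theorem cannot be replaced by ``nuclear'', whatever the space. Indeed, every infinite-dimensional space has a subspace $Y$ with a basis. If $P_k$ are the basis projections, then $D=\sum_k\bigl(k^{-1/2}-(k+1)^{-1/2}\bigr)P_k$ is compact and has the eigenvalues $k^{-1/2}$. These are not square-summable, so $D$ is not $2$-summing (see \cite{pietsch}), and hence not nuclear as a map into the ambient space. Also, no Banach lattice can answer Question 1 or Question 2: an infinite-dimensional lattice contains a normalized disjoint sequence, and Example \ref{example} applies to it.
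\end{remark}

We end with the application to the WMP. It uses Holub's theorem \cite[Theorem 2]{holub}: if $E$ and $Z$ are reflexive, $E$ has the approximation property, and every operator from $E$ into $Z$ attains its norm, then every such operator is compact.

\begin{proof}[Proof of Corollary \ref{corwmp}]
Let $Q:X\to X/Z$ be the quotient map. Given $T:Y\to Z$, write $T=c\iota_Y+S$ with $S:Y\to X$ compact. Then $0=QT=cQ|_Y+QS$, and $Q|_Y$ is not compact, so $c=0$. Thus all operators from $Y$ into $Z$ are compact, and so are all operators from $Y\oplus_\infty\K$ into $Z$. By reflexivity they attain their norms, and $(Y\oplus_\infty\K,Z)$ has the WMP.

Next, $Q$ is not bounded below on any infinite-dimensional closed subspace $Y_0$ of $Y$. Otherwise $Y_0+Z$ would be a closed direct sum, and its projection onto $Y_0$ would contradict the Main Theorem. Mazur's construction now gives a normalized basic sequence $(u_k)\subset Y$ with $\|Qu_k\|<2^{-k}$. Let $E$ be its closed span, let $(u_k^*)$ be the coefficient functionals, and choose $z_k\in Z$ with $\|u_k-z_k\|<2^{-k}$. The operator
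$$u\longmapsto u+\sum_ku_k^*(u)(z_k-u_k)$$
maps $E$ into $Z$. It is a compact perturbation of $\iota_E$, so it is not compact.

By Holub's theorem, some operator $T_0:E\to Z$ does not attain its norm. Then neither does $(x,t)\mapsto T_0x$ on $E\oplus_\infty\K$. If $(x_k)\subset S_E$ satisfies $\|T_0x_k\|\to\|T_0\|$, the vectors $(x_k,1)$ form a maximizing sequence for this operator that is not weakly null. Therefore $(E\oplus_\infty\K,Z)$ fails the WMP.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ai} I. Amemiya and T. Ito, {\it Weakly null sequences in James spaces on trees}, Kodai Math. J. 4 (1981), 418--425.

\bibitem{aost} G. Androulakis, E. Odell, Th. Schlumprecht and N. Tomczak-Jaegermann, {\it On the structure of the spreading models of a Banach space}, Canad. J. Math. 57 (2005), 673--707.

\bibitem{as} G. Androulakis and Th. Schlumprecht, {\it Strictly singular, non-compact operators exist on the space of Gowers and Maurey}, J. London Math. Soc. (2) 64 (2001), 655--674.

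\bibitem{afh} S. A. Argyros, D. Freeman, R. Haydon, E. Odell, Th. Raikoftsalis, Th. Schlumprecht and D. Zisimopoulou, {\it Embedding uniformly convex spaces into spaces with very few operators}, J. Funct. Anal. 262 (2012), 825--849.

\bibitem{ah} S. A. Argyros and R. G. Haydon, {\it A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem}, Acta Math. 206 (2011), 1--54.

\bibitem{am} S. A. Argyros and P. Motakis, {\it A reflexive hereditarily indecomposable space with the hereditary invariant subspace property}, Proc. London Math. Soc. (3) 108 (2014), 1381--1416.

\bibitem{aron} R. M. Aron, D. Garc\'ia, D. Pellegrino and E. V. Teixeira, {\it Reflexivity and nonweakly null maximizing sequences}, Proc. Amer. Math. Soc. 148 (2020), 741--750.

\bibitem{bl} Y. Benyamini and J. Lindenstrauss, {\it Geometric Nonlinear Functional Analysis, Vol. 1}, American Mathematical Society, 2000.

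\bibitem{cmr} A. Costa, V. Miranda and G. Ribeiro, {\it The weak maximizing property is not inherited by subspaces of the domain}, arXiv preprint, September 2026.

\bibitem{djm} S. Dantas, M. Jung and G. Mart\'inez-Cervantes, {\it Some remarks on the weak maximizing property}, J. Math. Anal. Appl. 504 (2021), 125433.

\bibitem{djt} J. Diestel, H. Jarchow and A. Tonge, {\it Absolutely Summing Operators}, Cambridge University Press, 1995.

\bibitem{ferenczi} V. Ferenczi, {\it Operators on subspaces of hereditarily indecomposable Banach spaces}, Bull. London Math. Soc. 29 (1997), 338--344.

\bibitem{gowerstree} W. T. Gowers, {\it A Banach space not containing $c_0$, $\ell_1$ or a reflexive subspace}, Trans. Amer. Math. Soc. 344 (1994), 407--420.

\bibitem{gowersremark} W. T. Gowers, {\it A remark about the scalar-plus-compact problem}, in: Convex Geometric Analysis, MSRI Publ. 34, Cambridge University Press, 1999, 111--115.

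\bibitem{gm} W. T. Gowers and B. Maurey, {\it The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993), 851--874.

\bibitem{holub} J. R. Holub, {\it Reflexivity of $L(E,F)$}, Proc. Amer. Math. Soc. 39 (1973), 175--177.

\bibitem{lindenstrauss} J. Lindenstrauss, {\it Some open problems in Banach space theory}, S\'eminaire Choquet 15 (1975/76), Expos\'e 18.

\bibitem{mr} B. Maurey and H. P. Rosenthal, {\it Normalized weakly null sequence with no unconditional subsequence}, Studia Math. 61 (1977), 77--98.

\bibitem{os} E. Odell and Th. Schlumprecht, {\it The distortion problem}, Acta Math. 173 (1994), 259--281.

\bibitem{oskrivine} E. Odell and Th. Schlumprecht, {\it On the richness of the set of $p$'s in Krivine's theorem}, in: Geometric Aspects of Functional Analysis, Oper. Theory Adv. Appl. 77, Birkh\"auser, 1995, 177--198.

\bibitem{pietsch} A. Pietsch, {\it Eigenvalues and $s$-Numbers}, Cambridge University Press, 1987.

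\bibitem{schlumprecht} Th. Schlumprecht, {\it How many operators exist on a Banach space?}, in: Trends in Banach Spaces and Operator Theory, Contemp. Math. 321, American Mathematical Society, 2003, 295--333.

\end{thebibliography}

\end{document}
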